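\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\one}{\mathbf 1}\newcommand{\ve}{\varepsilon}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\sD}{\mathsf D}\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\fl}[1]{[\![#1]\!]}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Hydrodynamic limit of the SOS model]{Hydrodynamic limit of the solid-on-solid model at high temperature}
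\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the hydrodynamic limit for the Glauber dynamics of the $(2+1)$-dimensional solid-on-solid model at high temperature. Under diffusive scaling the integer-valued height converges, for all times, to the anisotropic curvature flow predicted by Spohn, with the mobility given by the Green--Kubo formula. The limit is a gradient flow of linear growth, which we formulate as a variational inequality and prove to be well-posed. We show that the mobility is continuous, is bounded away from zero and satisfies the Einstein relation. In addition, we prove that a flat surface driven by a small field grows at a speed of the order of the field, uniformly in the volume.
\end{abstract}

\maketitle

\section{Introduction}

We study the large-scale motion of the solid-on-solid (SOS) surface. A configuration is a function $h\in\Z^\Lambda$ on the torus $\Lambda=(\Z/N\Z)^2$, with energy and Gibbs weight
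\[
H(h)=\beta\sum_{\{x,z\}:\,x\sim z}|h_x-h_z|,\qquad \mu(h)=e^{-H(h)} .
\]
In the Glauber dynamics with field $\lambda$, the configuration $h$ jumps to $h\pm\delta_x$ at rate
\begin{equation}\label{eq:rates}
c_x^{\lambda,\pm}(h)=\kappa\big(H(h\pm\delta_x)-H(h)\mp\lambda\big),
\end{equation}
where $\kappa:\R\to(0,\infty)$ is locally Lipschitz and $\kappa(r)=e^{-r}\kappa(-r)$. The Metropolis rates $\kappa(r)=1\wedge e^{-r}$ are an example.

Spohn \cite{Sp} predicted that, for $\lambda=\alpha/N$, the rescaled height $N^{-1}h_{\lfloor N\xi\rfloor}(N^2\tau)$ converges to the solution of
\begin{equation}\label{eq:pde}
\partial_\tau u=M(\nabla u)\big(\dv\nabla\sigma(\nabla u)+\alpha\big)\qquad\text{on }\T=\R^2/\Z^2 .
\end{equation}
Here $\sigma$ is the surface tension, and the mobility is given by the Green--Kubo formula
\begin{equation}\label{eq:GK}
M(p)=\pi_p[c_0]-\int_0^\infty\sum_{x\in\Z^2}\pi_p[b_x\,P_sb_0]\,ds .
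\end{equation}
In \eqref{eq:GK}, $\pi_p$ is the ergodic gradient Gibbs measure of slope $p$, $P_s$ is the semigroup on $\Z^2$ for $\lambda=0$, and $c_x=c_x^{0,+}$, $b_x=c_x^{0,+}-c_x^{0,-}$.

There are two obstacles to a proof. First, the drift $b_x$ is not a discrete divergence, so the system is of non-gradient type. Second, an integer-valued surface cannot be shifted by a small amount, and at low temperature the lattice does pin it. One therefore has to show, out of equilibrium, that the lattice produces no friction on the scales between $1$ and $N$. We do this by convolving $\mu$ with Gaussian noise of variance $t$ and letting $t$ run from $0$ to order $N^2$. A maximum principle shows that the periodicity in the height is forgotten at a polynomial rate, uniformly in the configuration (Theorem \ref{thm:static}). This allows us to transport the microscopic force to the macroscopic scale, where it becomes the Yosida approximation of $-\dv\nabla\sigma(\nabla u)$.

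There is an absolute constant $\beta_0>0$ such that the following results hold for all $0<\beta\le\beta_0$.

\textit{Hydrodynamic limit:} Let the initial configurations have energy $O(N^2)$ and a continuous limit profile. Then the rescaled height converges, at every time, to the unique solution of \eqref{eq:pde} (Theorem \ref{thm:hydro}). No smoothness of the solution is assumed. The same coefficient $M$ multiplies the curvature and the field, which is the Einstein relation.

\textit{Properties of the coefficients:} The gradient of $\sigma$ is Lipschitz continuous (Corollary \ref{cor:C11}). The mobility is continuous and bounded away from zero (Theorem \ref{thm:mobility}).

\textit{Linear growth:} A flat surface in a field $\lambda\in(0,1]$ grows at a speed between $c\lambda$ and $C\lambda$, with constants independent of $N$ (Theorem \ref{thm:growth}). This is the dynamical signature of the rough phase predicted by Chui and Weeks \cite{CW}.

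We do not reach the roughening point, and the low-temperature case, in which facets appear, is not treated.

\subsection{Known results and comparison}

For real heights, uniformly convex potentials and Langevin dynamics, the hydrodynamic limit was proved by Funaki and Spohn \cite{FuS} and quantified by Armstrong and Dario \cite{AD}. That dynamics is of gradient type, commutes with all real shifts, and has constant mobility. Curvature flows have also been derived for spin systems with Kac potentials \cite{KS} or fast stirring \cite{Fu}, where a further limit produces a deterministic equation on an intermediate scale.

For discrete surfaces in dimension $2+1$, the closest result is that of Laslier and Toninelli \cite{LT}. They prove the hydrodynamic limit for a lozenge tiling dynamics with non-local updates, which has a gradient structure and determinantal Gibbs measures. For single-site dynamics the available results concern mixing times, see \cite{AT26} for lozenge tilings, \cite{CLMST} for the low-temperature SOS model, and the survey \cite{To}. An Einstein relation for SOS-type interfaces of fixed size is proved in \cite{Sc}. We know of no earlier proof of \eqref{eq:pde}, or of the positivity of \eqref{eq:GK}, for the $(2+1)$-dimensional SOS model at any positive temperature.

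In equilibrium, roughness at high temperature is due to Fr\"ohlich and Spencer \cite{FrS}, see \cite{OS} for tilted surfaces and \cite{BPR} for the scaling limit of the discrete Gaussian model. These results are not used here. We do use Sheffield's theory of gradient Gibbs measures \cite{Sh}.

The Gaussian regularization is a form of the Polchinski flow \cite{BK,BB}, or of stochastic localization \cite{CE}. The propagation of Fisher information along it is the multiscale Bakry--\'Emery argument of Bauerschmidt and Bodineau \cite{BB}. Bounding a covariance matrix with nonnegative entries by its row sums is as in \cite{BD}. The use of entropy production and of correctors goes back to \cite{GPV,Va}, and our uniqueness proof adapts B\'enilan's comparison with an implicit Euler scheme \cite{Be}.

\subsection{Structure of the paper}

In Section \ref{sec:pde} we formulate \eqref{eq:pde} as a variational inequality and prove uniqueness. Section \ref{sec:static} treats the regularized Gibbs measure, and Section \ref{sec:transport} draws the consequences for measures out of equilibrium. Local equilibrium is proved in Section \ref{sec:LE}, and the mobility is identified in Section \ref{sec:mob}. The results on the dynamics follow in Section \ref{sec:dyn}. Correctors and recovery sequences are constructed in the Appendix.

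\subsection{Notation}

Constants $C,c>0$ may change from line to line and never depend on $N$. We write $d(x,z)$ for the graph distance, $|p|_1=|p_1|+|p_2|$, $\one=(1,\dots,1)\in\R^\Lambda$, and $(\cdot,\cdot)$, $\|\cdot\|$ for the scalar product and norm of $L^2=L^2(\T)$. For $y\in\R^\Lambda$ let $u^y(\xi)=N^{-1}y_{\lfloor N\xi\rfloor}$. For a function $\chi$ on $\T$, let $\chi_x$ be its average over the cell $\{\lfloor N\xi\rfloor=x\}$. A \emph{local function} $\varphi$ is a bounded function of finitely many height differences, and $\varphi_x$ is its translate by $x$.

Let $D_x\Gamma(h)=\Gamma(h+\delta_x)-\Gamma(h)$. Let $L=\sum_xL_x$ be the generator for $\lambda=0$, with Dirichlet form $\cE(f,\Gamma)=\sum_x\mu[c_xD_xfD_x\Gamma]$. Since $|D_xH|\le4\beta$, the rates are bounded above and below. All probability measures $\nu$ on $\Z^\Lambda$ below have exponential moments of every order. With $f=\nu/\mu$ and $S$ the Shannon entropy, we set
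\[
\cD(\nu)=\cE(\sqrt f,\sqrt f),\qquad \cH(\nu)=\nu[\log f]=\nu[H]-S(\nu).
\]
The Cauchy--Schwarz inequality, and summation along a spanning tree, give
\begin{gather}
|\cE(f,\Gamma)|^2\le C\,\cD(\nu)\sum_x\|D_x\Gamma\|_\infty^2,\label{eq:CS}\\
S(\nu)\le\tfrac12\nu[H]+CN^2+C\log(2+\nu|h_0|).\label{eq:S}
\end{gather}

\section{Variational inequalities for the limit equation}\label{sec:pde}

In this section we use the following properties, which are verified in Sections \ref{sec:LE} and \ref{sec:mob}.
\begin{enumerate}
\item[(A)] $\sigma$ is strictly convex, $\sigma(rp)/r\to\beta|p|_1$ as $r\to\infty$, and $\nabla\sigma$ is Lipschitz. The function $M$ is continuous and $c\le M\le C$.
\end{enumerate}
For $u\in BV(\T)\subset L^2$, with $Du=\nabla u\,d\xi+D^su$, let
\[
\cF(u)=\int_\T\sigma(\nabla u)\,d\xi+\beta|D^su|_1(\T),
\]
and let $\cF=+\infty$ on $L^2\setminus BV$. This functional is convex and lower semicontinuous, and piecewise affine functions are dense in energy. By approximation, $\cF(u\vee v)+\cF(u\wedge v)\le\cF(u)+\cF(v)$. These facts do not use the smoothness of $\sigma$. If $\sigma\in C^1$, differentiation in smooth directions shows that $\partial\cF(u)$ is empty or consists of $-\dv\nabla\sigma(\nabla u)$ alone.

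\begin{defn}\label{def:sol}
A function $u\in H^1(0,T;L^2)$ is a \emph{solution} to \eqref{eq:pde} with initial value $u_0$ if $u(0)=u_0$ and, for almost all times, $u\in BV$ and
\[
\cF(w)-\cF(u)\ge\int_\T\Big(\alpha-\frac{\partial_\tau u}{M(\nabla u)}\Big)(w-u)\,d\xi\qquad\forall w\in L^2 .
\]
\end{defn}

\begin{thm}\label{thm:unique}
Assume (A) and let $u_0$ be continuous. Then \eqref{eq:pde} has at most one solution with initial value $u_0$.
\end{thm}

\begin{proof}
Let $u$ be a solution and put $m=1/M$.

\emph{Step 1: Comparison with translating functions.} Let $g$ be Lipschitz with $\partial\cF(g)\ne\emptyset$, and let $z\in C^1([0,T])$, $\delta>0$. Suppose that $u_0\le g+z(0)$ and
\begin{equation}\label{eq:super}
m(\nabla g)z'+\partial\cF(g)-\alpha\ge\delta\qquad\text{a.e. on }\{u>g+z\}.
\end{equation}
We claim that $u\le g+z$.

Put $w=u-g-z$ and $W(\tau)=\sup_{\tau'\le\tau}w(\tau')^+$. Then $W\in H^1(0,T;L^2)$, and $W'\ge0$ equals $w'$ a.e.\ on $\{w=W>0\}$ and vanishes a.e.\ elsewhere. Let $J(v)=\cF(g+v)-\cF(g)-(\partial\cF(g),v)$ and $\zeta=\partial\cF(u)-\partial\cF(g)\in\partial J(w)$. For a grid $\tau_1<\tau_2<\dots$, let $W_0=0$ and $W_k=W_{k-1}\vee w(\tau_k)$. Submodularity and the subgradient inequality give
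\[
J(W_k)-J(W_{k-1})\le J(w(\tau_k))-J(w(\tau_k)\wedge W_{k-1})\le(\zeta(\tau_k),W_k-W_{k-1}).
\]
Choose grids of vanishing mesh along which the step approximations of $\zeta$ converge in $L^2(0,T;L^2)$. The increments of $W_k$ are dominated by those of $w$, so the difference quotients converge weakly to $W'$. Hence
\begin{equation}\label{eq:JW}
J(W(\tau))\le\int_0^\tau(\zeta,W')\,d\tau' .
\end{equation}
In particular $W\in BV$, and $\nabla W=\nabla w$ a.e.\ on $\{W=w\}$. Let
\[
B=\sigma(\nabla g+\nabla W)-\sigma(\nabla g)-\nabla\sigma(\nabla g)\cdot\nabla W .
\]
Bounding $(\partial\cF(g),W)$ by the one-sided derivative of $\cF$ at $g$ gives $\int B\le J(W)$. By (A) and the boundedness of $\nabla g$, we have $|z'||m(\nabla u)-m(\nabla g)|\le\delta+C\sqrt B$ on $\{W=w\}$. Thus \eqref{eq:super} yields
\[
\zeta W'\le-c(W')^2+C\sqrt B\,W'\le-\tfrac c2(W')^2+CB .
\]
By \eqref{eq:JW} and Gronwall's lemma, $W'=0$, which is the claim. The corresponding lower bound is proved in the same way.

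\emph{Step 2: The implicit Euler scheme.} Let $g_0$ be smooth with $\|g_0-u_0\|_\infty\le\delta$, and let $\theta>0$. We construct Lipschitz functions $g_k$ with
\begin{equation}\label{eq:euler}
\frac{g_k-g_{k-1}}\theta=M(\nabla g_k)(\alpha-\partial\cF(g_k)),\qquad\|g_k-g_{k-1}\|_\infty\le A\theta,
\end{equation}
where $A=C(|\alpha|+\|D^2g_0\|_\infty)$ also bounds $|M(\nabla g_0)(\alpha-\partial\cF(g_0))|$. To this end mollify $M$ and $\sigma$, and add a small multiple of $|p|^2$ to $\sigma$. The equations become uniformly elliptic and have smooth solutions. By the maximum principle, $g_{k-1}\mapsto g_k$ is a contraction in $L^\infty$. This gives the bound in \eqref{eq:euler} and, by translation invariance, $\Lip(g_k)\le\Lip(g_0)$. When the regularization is removed, a subsequence converges uniformly. Testing the equation with the difference to the limit and using strict convexity, we see that the gradients converge in measure. Thus \eqref{eq:euler} holds.

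\emph{Step 3: Conclusion.} Let $\mathsf P$ be a Poisson process of rate $1/\theta$ and put $z_k(\tau)=\delta(1+\tau)+A\theta\,\E|\mathsf P_\tau-k|$. Then
\[
z_k(0)=\delta+Ak\theta,\qquad z_0'=A+\delta,\qquad z_k'=\delta+\frac{z_{k-1}-z_k}\theta .
\]
Step 1 gives $u\le g_0+z_0$. If $u\le g_{k-1}+z_{k-1}$, then $g_k-g_{k-1}<z_{k-1}-z_k$ on $\{u>g_k+z_k\}$. By \eqref{eq:euler} this is \eqref{eq:super}, with $c\delta$ in place of $\delta$. By induction, and arguing likewise from below, $|u-g_k|\le z_k$ for all $k$. For $\theta=\tau/k$ we have $z_k(\tau)\le\delta(1+\tau)+A\tau/\sqrt k$, and two solutions differ by at most twice this amount. Let $k\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Gaussian regularization of the Gibbs measure}\label{sec:static}

Let $\gamma_t$ be the density of $\mathcal N(0,tI)$ on $\R^\Lambda$. We set
\[
\rho_t(y)=\sum_h\mu(h)\gamma_t(y-h),\qquad V_t=-\log\rho_t,\qquad G=G_t=-\operatorname{Hess}V_t,
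\]
and write $\av{\cdot}_{t,y}$ and $\Cov$ for expectation and covariance under the probability measure $\mu(h)\gamma_t(y-h)/\rho_t(y)$. Then $V_t(y+\one)=V_t(y)$ and
\[
\nabla V_t=t^{-1}(y-\av h_{t,y}),\qquad G_{xz}=t^{-2}\Cov(h_x,h_z)-t^{-1}\delta_{xz}.
\]
With $\cL=\frac12\Delta-\nabla V\cdot\nabla$, the heat equation for $\rho$ gives
\begin{equation}\label{eq:flow}
\partial_tV=\tfrac12\Delta V-\tfrac12|\nabla V|^2,\qquad\partial_tG=\cL G+G^2,\qquad\partial_t\av\Psi_{t,\cdot}=\cL\av\Psi_{t,\cdot}.
\end{equation}
Since $H$ is submodular, the FKG inequality holds. Hence $G_{xz}\ge0$ for $x\neq z$, and
\begin{equation}\label{eq:FKG}
|\partial_z\av\Psi_{t,y}|\le t^{-1}\sum_x\|D_x\Psi\|_\infty\Cov(h_x,h_z).
\end{equation}
As $|D_xH|\le4\beta$, the variables $h_x-y_x$ have Gaussian tails uniformly in $y$. Thus all derivatives of $V_t$ are bounded, locally uniformly in $t>0$, and the parabolic maximum principle applies to bounded functions on $\R^\Lambda$.

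\begin{lem}\label{lem:dob}
For every $t_0$ there is $C$ such that, for all sufficiently small $\beta$, all $t\le t_0$ and all $y$,
\begin{equation}\label{eq:dob1}
0\le\Cov(h_x,h_z)\le C(C\beta)^{d(x,z)} .
\end{equation}
Moreover, for $f\ge0$ of at most exponential growth,
\begin{equation}\label{eq:dob2}
\sum_x\Cov(f,h_x)^2\le C\av f\sum_x\Big\langle(D_x\sqrt f)^2(1+|y_x-h_x|)^2\big(1\wedge e^{\frac{2(y_x-h_x)-1}{2t}}\big)\Big\rangle .
\end{equation}
\end{lem}

\begin{proof}
Let $q$ be the conditional law of $h_x$ given the other heights. The second differences of $-\log q$ are at least $1/t_0$, and its mode and mean lie within $C$ of $y_x$. Moving a neighbour by one unit changes $q$ by a factor in $[e^{-2\beta},e^{2\beta}]$, hence by at most $C\beta$ in the Wasserstein distance $W_1$. Let $A_{xz}=C\beta1_{x\sim z}$. Dobrushin's comparison theorem, in the Wasserstein form of \cite{Fo}, states that
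\[
|\nu'[h_x]-\av{h_x}|\le\sum_{k\ge0}(A^k\mathsf b)_x
\]
for a probability measure $\nu'$ whose conditional law at $z$ is at mean $W_1$-distance $\mathsf b_z$ from that of $\av\cdot$. Taking $\nu'$ with density proportional to $e^{\ve h_z}$ and letting $\ve\to0$ gives \eqref{eq:dob1}.

Now let $\nu'$ have density $f/\av f$. For a $1$-Lipschitz function $F$ on $\Z$ we have $|\Cov_q(f,F)|\le\sum_k|D_xf(k)|\Cov_q(1_{h_x>k},h_x)$. Summing the tail of $q$ on the side of $k$ opposite to the mode gives
\[
\Cov_q(1_{h_x>k},h_x)\le C(1+|y_x-k|)\,\big(q(k)\wedge q(k+1)\big).
\]
By the Cauchy--Schwarz inequality, $\av f^2\mathsf b_x^2$ is therefore bounded by the $x$-th term on the right of \eqref{eq:dob2}. Since $\|\sum_kA^k\|\le2$, \eqref{eq:dob2} follows.
\end{proof}

The main result of this section says that the row sums of $G$, which measure the dependence of $V$ on the absolute height, decay rapidly.

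\begin{thm}\label{thm:static}
There are absolute constants $t_0\ge1$ and $\beta_0\in(0,1]$ such that, for $\beta\le\beta_0$, $t\ge t_0$ and all $N$, $y$, with $\ell=\ell_t=\sqrt{t/t_0}$:
\begin{enumerate}
\item[(i)] $|(G\one)_x|\le t^{-100}$ for all $x$;
\item[(ii)] $|G_{xz}|\le4t^{-1}e^{-8d(x,z)/\ell}$ for all $x,z$;
\item[(iii)] $\sum_{x,z}G_{xz}(v_x-v_z)^2\le N^2$ for all $1$-Lipschitz $v:\Lambda\to\R$.
\end{enumerate}
In particular, $G\le t^{-100}I$ and $\sum_z\Cov(h_x,h_z)\le2t$.
\end{thm}

\begin{proof}
The last sentence follows from (i), because the off-diagonal entries of $G$ are nonnegative. In Steps 2--4 the constants $C,c$ are absolute. In particular, they do not depend on $t_0$, which is taken large.

\emph{Step 1: The initial scale.} For $\beta=0$ the matrix $G$ is diagonal, and $|G_{xx}|\le Ce^{-2\pi^2t}$ for $t\ge1$ by Poisson summation. At $t=t_0$, the conditional laws of $h_x$ are within a factor $e^{\pm4\beta(|h_x-y_x|+C_{t_0})}$ of the law for $\beta=0$. So $G_{xx}$ converges uniformly as $\beta\to0$. By \eqref{eq:dob1} we may choose $\beta_0$ such that
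\begin{equation}\label{eq:init}
\sum_z|G_{xz}|e^{8d(x,z)}\le e^{-t_0}\qquad\text{at }t=t_0 .
\end{equation}
Let $\eta(t)=\sup_{x,y}|(G\one)_x|$. For fixed $N$ this is continuous in $t$. We assume $\eta(t)\le t^{-100}$ on $[t_0,T]$ and prove (ii), (iii) and $\eta(t)\le\frac12t^{-100}$ there. The theorem then follows by continuity.

\emph{Step 2: Spatial decay.} For $a\ge0$ and $1$-Lipschitz $v$, let $G^{a,v}$ have entries $G_{xz}\cosh(a(v_x-v_z))$, and put
\[
s(t,a)=\sup_{y,v}\lambda_{\max}(G^{a,v})^+ .
\]
By the Perron--Frobenius theorem, $\lambda_{\max}$ increases with the off-diagonal entries. Thus $s$ increases with $a$, and $s(t,0)\le\eta(t)$. Since $\cosh(r/2)\le\frac34+\frac14\cosh r$,
\begin{equation}\label{eq:half}
s(t,a/2)\le\eta(t)+\tfrac14s(t,a).
\end{equation}
The conjugated matrix $e^{av}Ge^{-av}$ solves the same equation \eqref{eq:flow} as $G$. Its symmetric part is $G^{a,v}$, and the square of its antisymmetric part is nonpositive. Hence $(\partial_t-\cL)G^{a,v}\le(G^{a,v})^2$. Testing with a top eigenvector shows that $\lambda_{\max}$ is a viscosity subsolution of $(\partial_t-\cL)\lambda_{\max}=\lambda_{\max}^2$. By the maximum principle,
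\begin{equation}\label{eq:ric}
s(t,a)\le\frac{s(r,a)}{1-(t-r)s(r,a)},\qquad r\le t,
\end{equation}
as long as the denominator is positive.

Let $t_k=2^kt_0\le T$, $a_k=8\cdot2^{-k}$ and $s_k=4^ks(t_k,a_k)$. Then $s_0\le e^{-t_0}$, and \eqref{eq:half}, \eqref{eq:ric} give
\[
s_{k+1}\le4^{k+1}t_{k+1}^{-100}+\frac{s_k}{1-2^{-k}t_0s_k}.
\]
By induction, $s_k\le2(e^{-t_0}+t_0^{-100})\le t_0^{-2}$. Given $t$, choose $k$ with $4^kt_0\le t<4^{k+1}t_0$. Then $t_k\le t$, $a_k\ge8/\ell$ and $s(t_k,a_k)\le4/(tt_0)$. So \eqref{eq:ric} yields
\begin{equation}\label{eq:tilt}
s(t,8/\ell)\le1/t .
\end{equation}
For $a=8/\ell$, the symmetric matrix $I+tG^{a,v}$ has nonnegative entries and norm at most $2$. Its entries are thus at most $2$, and the choice $v=d(\cdot,z)$ gives (ii). Claim (iii) follows from
\[
\frac{a^2}2\sum_{x,z}G_{xz}(v_x-v_z)^2\le\one\cdot(G^{a,v}-G)\one\le\frac{2N^2}t .
\]

\emph{Step 3: Decay of oscillating functions.} Write $\bar\varphi(y)=\int_0^1\varphi(y+r\one)\,dr$. Call $\varphi$ \emph{oscillating} if $\varphi(\cdot+\one)=\varphi$ and $\bar\varphi=0$. The operator $\bar\cL=\frac12\Delta-\nabla\bar V\cdot\nabla$ commutes with all shifts along $\one$, so its flow preserves this property. For $x\in\Lambda$ let $w_z=e^{d(x,z)/\ell_t}$ and
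\[
\|\varphi\|_{x,t}^2=\sup_y\sum_zw_z^2\,\overline{(\partial_z\varphi)^2}(y).
\]
We claim that oscillating solutions of $\partial_t\varphi=\bar\cL\varphi$ with bounded derivatives satisfy
\begin{equation}\label{eq:decay}
\|\varphi(t)\|_{x,t}\le(r/t)^{200}\|\varphi(r)\|_{x,r},\qquad t_0\le r\le t\le T .
\end{equation}
Let $p=\nabla\varphi$, so that $\partial_tp=\bar\cL p+\bar Gp$, and let $q=\sum_zw_z^2p_z^2$. By \eqref{eq:tilt},
\[
(\partial_t-\bar\cL)q\le-\sum_{z,z'}w_z^2(\partial_z\partial_{z'}\varphi)^2+\frac1t\sum_z\Big(2-\frac{d(x,z)}\ell\Big)w_z^2p_z^2 .
\]
Since the lattice is two-dimensional, $\sum_zw_z^{-2}\le C\ell^2=Ct/t_0$. By the Cauchy--Schwarz inequality in $z$, the double sum is at least $ct_0t^{-1}\sum_{z'}(\one\cdot\nabla p_{z'})^2$. We average along $\one$ and apply Wirtinger's inequality to the oscillating functions $p_{z'}$. This gives
\[
(\partial_t-\bar\cL)\bar q\le-\frac{\bar q}t\,\inf_{r\ge0}\big(ct_0e^{-2r}+r-2\big)\le-\frac{400}t\,\bar q
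\]
for large $t_0$. The maximum principle proves \eqref{eq:decay}.

\emph{Step 4: Closing the estimate.} Let $U=V-\bar V$. Then $|\partial_xU|\le\eta\le t^{-100}$. Since $\operatorname{Var}(h_x)\le2t$ for all $y$, the variable $h_x-\av{h_x}$ is sub-Gaussian with variance proxy $2t$. The derivatives of $V$ of order $k\ge3$ are, up to sign, $t^{-k}$ times cumulants of $h$. They are therefore bounded by absolute constants $C_k$. Landau's inequality $\|F'\|_\infty^2\le4\|F\|_\infty\|F''\|_\infty$ and (ii) now give
\begin{equation}\label{eq:interp}
|\partial_z\partial_xU|\le Ct^{-25}e^{-4d(x,z)/\ell},\qquad|(\one\cdot\nabla)^{15}\partial_zU|\le C\ell^{30}.
\end{equation}
The first bound is the geometric mean of $Ct^{-50}$ and (ii). For the second, repeated use of Landau's inequality bounds $|\partial_{z_1}\cdots\partial_{z_{15}}\partial_zV|$ by $C\exp(-c\max_id(z,z_i)/\ell)$, which we sum over $z_1,\dots,z_{15}$.

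By \eqref{eq:flow}, and by an integration by parts along $\one$,
\begin{gather*}
\partial_tU=\bar\cL U-\frac12\sum_x\Big((\partial_xU)^2-\overline{(\partial_xU)^2}\Big),\\
U_{t_0}(y)=\sum_x\int_0^1(r-\tfrac12)\,\partial_xV_{t_0}(y+r\one)\,dr .
\end{gather*}
All terms in both sums are oscillating. The $x$-th terms have norms $\|\cdot\|_{x,t}\le Ct^{-124}$ and $\|\cdot\|_{x,t_0}\le e^{-t_0}$, by \eqref{eq:interp} and \eqref{eq:init} respectively. Duhamel's formula and \eqref{eq:decay} give $U_t=\sum_xU^x$ with $\|U^x\|_{x,t}\le Ct^{-123}$. Consequently the periodic function $F(r)=\partial_zU(y+r\one)$ satisfies
\[
\|F\|_{L^2(0,1)}\le Ct^{-123}\sum_xe^{-d(x,z)/\ell}\le Ct^{-122}.
\]
Finally, $F'(0)=-(G\one)_z$ and $\|F'\|_\infty\le C\|F\|_{L^2}^{9/10}\|F^{(15)}\|_{L^2}^{1/10}$. Hence $\eta(t)\le Ct^{-108}\le\frac12t^{-100}$ for large $t_0$.
\end{proof}

From now on $t_0$ is fixed and $0<\beta\le\beta_0$.

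\section{Transport of the entropy production}\label{sec:transport}

Let $h$ have law $\nu=f\mu$, let $B$ be an independent Brownian motion in $\R^\Lambda$, and put $Y_t=h+B_t$. The density of $Y_t$ is $f_t\rho_t$, where $f_t(y)=\av f_{t,y}$. Thus
\begin{equation}\label{eq:score}
\nabla\log f_t(Y_t)=\nabla V_t(Y_t)-t^{-1}\E[B_t\,|\,Y_t].
\end{equation}
Inside $\E$, functions of $(t,y)$ are evaluated at $y=Y_t$, and we write $\av\cdot_t=\av\cdot_{t,Y_t}$. Let $I_t=\E|\nabla\log f_t|^2$.

\begin{prop}\label{prop:transport}
The following estimates hold.
\begin{enumerate}
\item[(i)] $I_t\le Ce^{-c/t}\cD(\nu)$ for all $t>0$.
\item[(ii)] For bounded $\Psi$, $\ |\nu[\Psi]-\E\av\Psi_t|\le\int_0^t\big(I_r\,\E|\nabla\av\Psi_r|^2\big)^{1/2}dr$.
\item[(iii)] For every family of probability measures $\vartheta_h$ on $\Z^\Lambda$,
\[
\cH(\nu)\le Ct\,\cD(\nu)+\E\Big[\cH(\vartheta_h)+\frac1{2t}\int|h'-h|^2\,\vartheta_h(dh')\Big].
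\]
\item[(iv)] For $t_0\le t\le t'$ and $\chi\in C^\infty(\T)$,
\[
\frac1N\big|\E[\chi\cdot\nabla V_t]-\E[\chi\cdot\nabla V_{t'}]\big|\le C\sqrt{\cD(\nu)}\Big(\frac{\|\chi\|_\infty}t+\Lip(\chi)\frac{\sqrt{t'}}N\Big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $P_{r,t}$ be the Markov propagator of $\partial_t=\cL$. It is the conditional law of $Y_r$ given $Y_t$ when $h$ is distributed according to $\mu$, and $\int\rho_tP_{r,t}F=\int\rho_rF$.

(i): We have $\nabla f_t=\Cov(f,h)/t$. For $t\le t_0$, \eqref{eq:dob2} gives
\[
I_t\le Ct^{-2}\cD(\nu)\,\E\big[(1+|B_t^0|)^2\big(1\wedge e^{(2B^0_t-1)/2t}\big)\big]\le Ce^{-c/t}\cD(\nu),
\]
where $B^0$ is one coordinate of $B$. For $t\ge t_0$ we have $\partial_t\nabla f_t=\cL\nabla f_t+G\nabla f_t$ and $G\le t^{-100}I$. The Feynman--Kac formula gives $|\nabla f_t|\le CP_{t_0,t}|\nabla f_{t_0}|$. Hence $|\nabla f_t|^2/f_t\le CP_{t_0,t}(|\nabla f_{t_0}|^2/f_{t_0})$ and $I_t\le CI_{t_0}$.

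(ii): Under $\mu$, given $Y_t$, the processes $f_r(Y_r)$ and $\av\Psi_r$ are backward martingales. They converge to $f(h)$ and $\Psi(h)$ as $r\downarrow0$. By It\^o's formula,
\[
\av{f\Psi}_{t,\cdot}-f_t\av\Psi_{t,\cdot}=\int_0^tP_{r,t}(\nabla f_r\cdot\nabla\av\Psi_{r,\cdot})\,dr .
\]
Integrate against $\rho_t$.

(iii): In the same way, $\cH(\nu)=\frac12\int_0^tI_r\,dr+\E\log(f_t\rho_t)+\E V_t$. By convexity, $\E\log(f_t\rho_t)\le\int\gamma_t\log\gamma_t$. By the Gibbs variational principle,
\[
V_t(Y_t)\le\cH(\vartheta_h)-\int\log\gamma_t(Y_t-h')\,\vartheta_h(dh').
\]
Taking the expectation over $B_t$ and using (i) proves the claim.

(iv): We have $\E[\chi\cdot\nabla V_r]=\int\rho_r\,\chi\cdot\nabla f_r$. Its derivative in $r$ is $\int\rho_r\,G\chi\cdot\nabla f_r$, which is at most $\sqrt{I_r}\sup_y|G\chi|$ in modulus. Write $(G\chi)_x=(G\one)_x\chi_x+\sum_zG_{xz}(\chi_z-\chi_x)$. Since $\sum_{z\ne x}G_{xz}\le2/r$, Theorem \ref{thm:static} gives
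\[
|G\chi|\le r^{-100}N\|\chi\|_\infty+Cr^{-1/2}\Lip(\chi).
\]
Integrate over $r\in[t,t']$.
\end{proof}

\section{Local equilibrium}\label{sec:LE}

For a translation invariant gradient measure $Q$ on $\Z^2$, let $s(Q)$ be its specific entropy and $e(Q)=\beta Q[|\nabla h|_1]$ its specific energy, where $\nabla h=(h_{e_1}-h_0,h_{e_2}-h_0)$. The surface tension is
\[
\sigma(p)=\inf\{e(Q)-s(Q):\ Q[\nabla h]=p\}.
\]
We use the following results of Sheffield \cite[Chapters 2--4, 6, 8, 9]{Sh}.
\begin{enumerate}
\item[(S1)] The function $\sigma$ is strictly convex on $\R^2$.
\item[(S2)] For each $p$ there is exactly one ergodic gradient Gibbs measure $\pi_p$ with finite energy and slope $p$. It is tail trivial and $e(\pi_p)-s(\pi_p)=\sigma(p)$.
\item[(S3)] Every translation invariant gradient Gibbs measure of finite energy is a mixture $Q=\int\pi_p\,\varpi(dp)$, and $s(Q)=\int s(\pi_p)\,\varpi(dp)$.
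\end{enumerate}
Clearly $\sigma$ is even. Since $\sigma(p)\le\beta|p|_1$ and $s\le C\log(2+e)$, we have $\sigma(rp)/r\to\beta|p|_1$. Thus (S1) implies, for a probability measure $\varpi$ with mean $\bar p$,
\begin{equation}\label{eq:Delta}
\mathsf X(\varpi,p):=\int\sigma\,d\varpi+\beta|p-\bar p|_1-\sigma(p)\ge0,\quad\text{with equality only if }\varpi=\delta_p .
\end{equation}
It follows that $p\mapsto\pi_p$ is weakly continuous. Indeed, if $p_k\to p$, every limit point of $\pi_{p_k}$ is a mixture as in (S3). The entropy is upper semicontinuous, and the energy lost in the limit is at least $\beta|p-\bar p|_1$. Hence $\mathsf X(\varpi,p)\le0$.

\begin{defn}
A sequence $\nu_N$ is \emph{admissible} if
\[
\sup_N\big(\cD(\nu_N)+N^{-2}\nu_N[H]+\nu_N\|u^h\|_{L^1}\big)<\infty
\]
and $u^h$ converges in law, in $L^1(\T)$, to a random function $u$. We then write $\sD=\limsup_N\cD(\nu_N)$.
\end{defn}

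Since $N^{-2}H(h)=\beta|Du^h|_1(\T)$, the bound alone implies tightness, and $u\in BV$ almost surely. A \emph{cylinder function} is a function $\Phi(u)=\phi((u,\chi^1),\dots,(u,\chi^k))$ with $\phi\in C_b^\infty$ and $\chi^i\in C^\infty(\T)$. Such a function changes by $O(N^{-3})$ in one jump. If $\Phi\ge1$, the normalized measures $\Phi(u^h)\nu_N$ are therefore admissible again, with $\sD$ multiplied by at most $C_\Phi$. We refer to this as \emph{weighting}. Every cylinder function is a difference of two weights. A \emph{test function} $T(u,\xi)$ is a finite sum of products $\Phi(u)\chi(\xi)$ with $\chi$ smooth.

\begin{prop}\label{prop:LE}
Let $\nu_N$ be admissible. Then $\liminf N^{-2}\cH(\nu_N)\ge\E\cF(u)$. For every test function $T$, local function $\varphi$ and $t\ge0$, with $\av{\varphi_x}_0:=\varphi_x(h)$,
\[
N^{-2}\sum_x\E\big[T(u^h,\cdot)_x\av{\varphi_x}_t\big]\to\E\int_\T T(u,\xi)\,\pi_{\nabla u(\xi)}[\varphi]\,d\xi .
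\]
\end{prop}

\begin{proof}
It suffices to argue along subsequences.

\emph{Step 1: The local limit.} Let $x$ be uniform on $\Lambda$. Along a subsequence, $u^h$, $x/N$ and the gradient field seen from $x$ converge jointly in law. Let $Q=Q_{u,\xi}$ be the conditional law of the third limit given the first two. It is translation invariant and has finite energy. The bound on $\cD$ reads
\[
\sum_x\sum_h\Big(\sqrt{\nu_N(h+\delta_x)}-e^{-D_xH(h)/2}\sqrt{\nu_N(h)}\Big)^2\le C .
\]
After division by $N^2$, it shows that $Q$ satisfies detailed balance at each site. So $Q$ is Gibbs, and $Q=\int\pi_p\,\varpi(dp)$ with $\varpi=\varpi_{u,\xi}$.

\emph{Step 2: Lower bound.} Tile $\Lambda$ by squares of side $n$. A configuration is determined by $h_0$, the gradients inside the squares and $O(N^2/n^2+nN)$ further gradients. Use subadditivity of $S$, average over the translates of the tiling, and use concavity. Letting $N\to\infty$ and then $n\to\infty$, we obtain from (S3) that
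\[
\limsup N^{-2}S(\nu_N)\le\E\int_\T s(Q)\,d\xi .
\]
Choose $K\le\infty$ such that $\{|u|=K\}$ is almost surely a null set. Let $h^K$ and $u^K$ be the truncations at $\pm\lfloor KN\rfloor$ and $\pm K$. Split each gradient of $h^K$ into its truncation at $\pm R$ and a remainder; their absolute values add up. Step 1 identifies the limit of the first part. To the remainder we apply lower semicontinuity of the total variation, and then Jensen's inequality given $u$. As $R\to\infty$ this yields
\[
\liminf N^{-2}\nu_N[H(h^K)]\ge\E\int_{\{|u|<K\}}\big(e(Q)+\beta|\nabla u-\bar p|_1\big)d\xi+\beta\,\E|D^su^K|_1(\T).
\]
Consequently,
\begin{equation}\label{eq:lower}
\liminf\frac{\nu_N[H(h^K)]-S(\nu_N)}{N^2}\ge\E\cF(u^K)+\E\int_{\{|u|<K\}}\mathsf X(\varpi,\nabla u)\,d\xi-o_K(1),
\end{equation}
where the error vanishes for $K=\infty$. That case is the first claim.

\emph{Step 3: Upper bound.} Let $K<\infty$. Take finitely many piecewise affine $w_j$, with recovery sequences $\vartheta_N^j$ as in Lemma \ref{lem:rec}. We apply Proposition \ref{prop:transport}(iii) with $t=\ve N^2$. For $\vartheta_h$ we take $\vartheta_N^j$ translated by $h-h^K$, with the best $j$. Since $H$ is subadditive and $H(h)=H(h^K)+H(h-h^K)$,
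\[
\limsup\frac{\nu_N[H(h^K)]-S(\nu_N)}{N^2}\le C\ve\sD+\E\min_j\Big(\cF(w_j)+\frac{\|w_j-u^K\|^2}{2\ve}\Big).
\]
Let the $w_j$ exhaust a countable set that is dense in energy, and then let $\ve\to0$. The right side becomes at most $\E\cF(u^K)$. By \eqref{eq:lower} and \eqref{eq:Delta}, $\varpi=\delta_{\nabla u}$. This is the second claim for $t=0$.

\emph{Step 4: Positive $t$.} For $\Psi=N^{-2}\sum_x\chi_x\varphi_x$, \eqref{eq:FKG}, \eqref{eq:dob1} and Theorem \ref{thm:static} give $|\nabla\av\Psi_r|\le C(1+r^{-1})/N$. By Proposition \ref{prop:transport}(i), (ii), $\E\av\Psi_t-\nu_N[\Psi]\to0$. Weighting concludes the proof.
\end{proof}

We next identify the regularization at the macroscopic scale. Let $\cF_\ve$ be the Moreau--Yosida approximation of $\cF$ and $R_\ve=(I+\ve\partial\cF)^{-1}$, so that $\nabla\cF_\ve=(I-R_\ve)/\ve$.

\begin{prop}\label{prop:yosida}
Let $t=\ve N^2$ and let $y=y^N$ satisfy $u^y=v^N+n^N$. Assume that $v^N$ and $n^N$ are constant on cells and bounded in $L^2$, and that $n^N\to0$ in the dual norm of $BV$.
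\begin{enumerate}
\item[(i)] Let $v^N\to v$ in $L^2$, and let $\nu_N$ have density proportional to $e^{\Gamma}$ with respect to $\av\cdot_{t,y}$, where $|\Gamma|\le CN$ and $|D_x\Gamma|\le C/N$. Then $\nu_N$ is admissible and $\nu_N\|u^h-R_\ve v\|^2\to0$.
\item[(ii)] If $v^N\to v$ in $L^1$, then $N^{-1}\chi\cdot\nabla V_t(y)\to(\nabla\cF_\ve(v),\chi)$ for all continuous $\chi$.
\end{enumerate}
\end{prop}

\begin{proof}
(i): Up to an error $O(1/N)$, $\nu_N$ minimizes
\[
N^{-2}\cH(\nu)+\frac1{2\ve}\nu\big[\|u^h\|^2-2(u^h,u^y)\big].
\]
Comparison with the point mass at $0$ and \eqref{eq:S} bound $N^{-2}\nu_N[H]$ and $\nu_N\|u^h\|^2$. Since $|D_x\log f|\le(|h_x-y_x|+1)/t+C/N$, this also bounds $\cD(\nu_N)$. By Proposition \ref{prop:LE} and Lemma \ref{lem:rec}, every limit law of $u^h$ minimizes $\E[\cF(u)+(\|u\|^2-2(u,v))/2\ve]$, and there is no loss in the second moment. The unique minimizer is $u=R_\ve v$.

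(ii): By Theorem \ref{thm:static}, the map $y\mapsto\av h_{t,y}$ is $2$-Lipschitz in $\ell^1$. We may thus replace $v^N$ by the cell averages of $v$. Now use (i) and $N^{-1}\chi\cdot\nabla V_t(y)=(u^y-\av{u^h}_{t,y},\chi)/\ve$.
\end{proof}

\begin{cor}\label{cor:C11}
The function $\sigma$ has a Lipschitz continuous gradient.
\end{cor}

\begin{proof}
We have $-v\cdot Gv=\frac12\sum_{x,z}G_{xz}(v_x-v_z)^2-\sum_x(G\one)_xv_x^2$. For Lipschitz functions $w,\chi$ on $\T$, Theorem \ref{thm:static} and Proposition \ref{prop:yosida} therefore give
\[
(\nabla\cF_\ve(w+\chi)-\nabla\cF_\ve(w),\chi)\le C\Lip(\chi)^2,
\]
uniformly in $\ve$. Hence $\cF(w+\chi)+\cF(w-\chi)-2\cF(w)\le C\Lip(\chi)^2$. For rational $p,q$, choose zigzag functions with $\nabla w=\pm p$ and $\nabla\chi=\pm q$. Since $\sigma$ is even, we get $\sigma(p+q)+\sigma(p-q)-2\sigma(p)\le C|q|^2$. Together with convexity this is the claim.
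\end{proof}

\section{Identification of the mobility}\label{sec:mob}

For a local function $g$, and with $\Lambda_R$ a square of side $R$, let
\[
\omega=1+D_0\sum_xg_x,\qquad\psi=b_0+Lg,\qquad\fl\psi^2=\sup_{p,R}R^{-2}\pi_p\Big[\Big(\sum_{x\in\Lambda_R}\psi_x\Big)^2\Big].
\]
We write $\omega^n,\psi^n$ for the functions belonging to the correctors $g^n$ of Lemma \ref{lem:corr}.

The letter $\Theta$ denotes a finite sum of functions $L_z\varphi$ with $\varphi$ local. Such sums are dense in the mean-zero subspace of $L^2(\pi_p)$. Indeed, a function orthogonal to all of them is annihilated by every $D_z$. It is then tail measurable, hence constant by (S2).

\begin{thm}\label{thm:mobility}
The function $M$ is continuous and $c\le M\le C$. If $\nu_N$ is admissible, then $\E\|\partial\cF(u)\|^2\le C\sD$ and, along a subsequence, for all smooth $\chi$,
\begin{equation}\label{eq:velocity}
\lim_{n\to\infty}\limsup_{N\to\infty}\Big|\frac1N\sum_x\chi_x\,\nu_N[\psi^n_x]+\E\big(M(\nabla u)\,\partial\cF(u),\chi\big)\Big|=0 .
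\end{equation}
\end{thm}

The proof rests on a two-scale limit of the force $N\nabla\log f_t$. Let $\cK$ be the Hilbert space of functions $k$ of $u$, $\xi$ and a gradient field, with $\|k\|_\cK^2=\E\int_\T\pi_{\nabla u(\xi)}[k^2]\,d\xi$. The products $T\varphi$ of test functions and local functions span a dense subspace.

\begin{prop}\label{prop:force}
Let $\nu_N$ be admissible. Then $\partial\cF(u)\neq\emptyset$ almost surely and $\E\|\partial\cF(u)\|^2\le C\sD$. Along a subsequence, for each integer $t\ge t_0$ there is $K_t\in\cK$ such that $\|K_t\|_\cK^2\le C\sD$ and
\begin{gather}
\big|(K_t,\Phi\chi(m+\Theta))_\cK-m\,\E[\Phi(u)(\partial\cF(u),\chi)]\big|\le C_{\Phi,m,\Theta}(1+\sD)\frac{\|\chi\|_\infty}{\sqrt t},\label{eq:K1}\\
\limsup_{N\to\infty}\Big|\frac1N\sum_x\chi_x\,\nu_N[\psi_x]+(K_t,\chi c_0\omega)_\cK\Big|\le C_t\sqrt\sD\,\|\chi\|_\infty\fl\psi\label{eq:K2}
\end{gather}
for all cylinder functions $\Phi$, smooth $\chi$, local $g$, all $\Theta$ and all $m\in\R$.
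\end{prop}

\begin{proof}
\emph{Step 1: The macroscopic force.} Let $t'=\ve N^2$. By the Sobolev inequality, $u^h$ is bounded in $L^2$ in probability, and so is $u^{B_{t'}}$. Up to its mean, the white noise $B_{t'}/N$ is the lattice divergence of $\nabla\Delta^{-1}B_{t'}/N$, whose entries are Gaussian with variance $O(\log N)$. Hence the norm of $u^{B_{t'}}$ in the dual of $BV$ is $O(N^{-1}\log N)$ in probability. By Proposition \ref{prop:yosida}(ii) and Skorokhod's theorem, $N^{-1}\chi\cdot\nabla V_{t'}(Y_{t'})$ converges in law to $(\nabla\cF_\ve(u),\chi)$.

By \eqref{eq:score}, for every $t$,
\begin{equation}\label{eq:score2}
\E\big|N^{-1}\chi\cdot(\nabla\log f_t-\nabla V_t)\big|^2\le\|\chi\|^2/t .
\end{equation}
As $I_{t'}\le C\cD(\nu_N)$, the variables above have bounded second moments, so their expectations converge. Bessel's inequality and Fatou's lemma give $\E\|\nabla\cF_\ve(u)\|^2\le C\sD$ for all $\ve$. As $\ve\downarrow0$, $\|\nabla\cF_\ve(u)\|$ increases. It stays bounded exactly when $\partial\cF(u)\ne\emptyset$, and then $\nabla\cF_\ve(u)\to\partial\cF(u)$ \cite[Proposition 2.6]{Br}. This proves the first claim. Letting $N\to\infty$ and then $\ve\to0$ in Proposition \ref{prop:transport}(iv), and weighting, we obtain
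\begin{equation}\label{eq:balance}
\limsup_{N\to\infty}\big|\E[\Phi(u^h)N^{-1}\chi\cdot\nabla V_t]-\E[\Phi(u)(\partial\cF(u),\chi)]\big|\le C_\Phi\sqrt\sD\,\frac{\|\chi\|_\infty}t .
\end{equation}

\emph{Step 2: Construction of $K_t$.} For $|r|\le1$ put
\[
Z_x^r=\frac{\gamma_t(y-h-r\delta_x)}{\gamma_t(y-h)}=e^{(2r(y_x-h_x)-r^2)/2t},\qquad Z_x=\int_0^1Z_x^r\,dr .
\]
Under $\av\cdot_{t,y}$, the variable $(y_x-h_x)/t$ has mean $\partial_xV_t$ and is sub-Gaussian with variance proxy $2/t$. The mean is bounded, because $|V_t(y+\delta_x)-V_t(y)|\le4\beta$ and $|\partial_x^2V_t|\le1/t$. Hence
\begin{equation}\label{eq:Z}
\av{(Z_x^r-1)^2}_{t,y}^{1/2}\le C\big(t^{-1/2}+|\partial_xV_t(y)|\big)\le C .
\end{equation}
We define
\[
(K_t,T\varphi)_\cK=\lim_{N\to\infty}\frac1N\sum_x\E\big[T(u^h,\cdot)_x\;\partial_x\log f_t\;\av{\varphi_xZ_x}_t\big].
\]
Let $k$ be a finite sum of products $T\varphi$. By the Cauchy--Schwarz inequality, \eqref{eq:Z}, Proposition \ref{prop:transport}(i) and Proposition \ref{prop:LE}, the modulus of the corresponding expression has upper limit at most $C\sqrt\sD\|k\|_\cK$. As $\cK$ is separable, the limits exist along a subsequence and define $K_t$.

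\emph{Step 3: Proof of \eqref{eq:K1}.} Since $L_z$ is symmetric with respect to $\mu$,
\[
\av{L_z\varphi}_{t,y}=\sum_\pm\big\langle\varphi\,c_z^{0,\pm}(Z_z^{\pm1}-1)\big\rangle_{t,y}.
\]
By \eqref{eq:score}, $\E|\nabla V_t|^2\le2I_t+2N^2/t$. Together with \eqref{eq:Z} this gives
\[
\limsup_{N\to\infty}N^{-2}\sum_x\E\big|\av{(m+\Theta_x)Z_x}_t-m\big|^2\le C_{m,\Theta}/t .
\]
Now \eqref{eq:K1} follows from \eqref{eq:score2} and \eqref{eq:balance}.

\emph{Step 4: Proof of \eqref{eq:K2}.} Let $\Gamma=N^{-1}\sum_x\chi_x(h_x+g_x)$ and $\Psi=L\Gamma=N^{-1}\sum_x\chi_x\psi_x$. Then $ND_x\Gamma=\chi_x\omega_x+O(1/N)$. With $\tilde f(h)=\int f_t(y)\gamma_t(y-h)\,dy$ we have
\[
\E\av\Psi_t=-\cE(\tilde f,\Gamma),\qquad D_x\tilde f(h)=\int\partial_xf_t(y)\,Z_x\,\gamma_t(y-h)\,dy .
\]
Therefore $\E\av\Psi_t\to-(K_t,\chi c_0\omega)_\cK$.

It remains to estimate the right side of Proposition \ref{prop:transport}(ii). Fix $r\le t$. By \eqref{eq:FKG}, \eqref{eq:dob1} and Theorem \ref{thm:static}(ii), $\partial_z\av{\psi_x}_{r,y}$ decays exponentially in $d(x,z)$, uniformly in $N$ and $y$. With $a_z=\sum_x\partial_z\av{\psi_x}_r$, it follows that
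\[
\E|\nabla\av\Psi_r|^2\le\|\chi\|_\infty^2N^{-2}\sum_z\E a_z^2+o(1).
\]
For any square $\Lambda_R$ put $\Psi_R=\sum_{x\in\Lambda_R}\psi_x$. The same decay, and the bound $C(1+r)$ on the covariance matrix of $h$, give
\[
\sum_{z\in\Lambda_R}a_z^2\le2|\nabla\av{\Psi_R}_r|^2+C_{r,\psi}R\le C\frac{1+r}{r^2}\av{\Psi_R^2}_r+C_{r,\psi}R .
\]
Average over the position of the square, apply Proposition \ref{prop:LE} to $\Psi_R^2$, and let $R\to\infty$. We find
\[
\limsup_{N\to\infty}\E|\nabla\av\Psi_r|^2\le C(1+r)r^{-2}\|\chi\|_\infty^2\fl\psi^2 .
\]
Moreover $|\nabla\av\Psi_r|\le C_{\psi,\chi}(1+r^{-1})$ by \eqref{eq:FKG}. Dominated convergence in $r$, using Proposition \ref{prop:transport}(i), finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mobility}]
\emph{Step 1: The velocity.} Let $K$ be a weak limit point of $K_t$ as $t\to\infty$. By \eqref{eq:K1} with $m=0$ and the density of the functions $\Theta$, $K$ does not depend on the gradient field. By \eqref{eq:K1} with $\Theta=0$, $K=\partial\cF(u)$. By Lemma \ref{lem:corr}, $\omega^n$ converges in $\cK$ to some $\omega^\infty$ with $\pi_{\nabla u}[c_0\omega^\infty]=M(\nabla u)$. Letting $n\to\infty$ and then $t\to\infty$ in \eqref{eq:K2} proves \eqref{eq:velocity}.

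\emph{Step 2: Test measures.} Fix $p$. We construct measures that carry a force in a region where the slope is close to $p$. Let $\zeta$ be smooth, supported in a small ball, with $\|\zeta\|^2=2$. Let $w_0$ be $p\cdot\xi$ times a fixed cutoff that equals $1$ near this ball. For $A>0$ and $j\in\mathbb N$ put
\[
a^j=A\zeta\cos(2\pi j\xi_1),\qquad v^j=w_0+\partial\cF(w_0)+a^j,\qquad w_j=R_1v^j .
\]
The functions $w_j$ are bounded in $BV$, and their minimality gives
\[
\cF(w_j)-\cF(w_0)-(\partial\cF(w_0),w_j-w_0)+\tfrac12\|w_j-w_0\|^2\le(a^j,w_j-w_0)=O(1/j).
\]
Thus $w_j\to w_0$ in $L^2$ and, by strict convexity, $\nabla w_j\to\nabla w_0$ in measure. Moreover,
\[
\partial\cF(w_j)=v^j-w_j=a^j+\partial\cF(w_0)+o(1)\quad\text{in }L^2,
\]
and $\partial\cF(w_0)$ vanishes on the support of $\zeta$.

Let $\nu_N=f\mu$ be the measure of Proposition \ref{prop:yosida}(i) with $\ve=1$, $y_x=Nv^j_x$ and $\Gamma=N^{-1}\sum_xa^j_xg^k_x$. It is admissible with $u=w_j$, and
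\[
ND_x\log f=v^j_x-h_x/N+a^j_x(\omega^k_x-1)+O(1/N).
\]
Put $F^j=\partial\cF(w_j)+a^j(\omega^k-1)\in\cK$. We expand $D_xf$ to first order and use Propositions \ref{prop:LE} and \ref{prop:yosida}(i). This gives
\begin{equation}\label{eq:testm}
\sD\le C\|F^j\|_\cK^2,\qquad\frac1N\sum_x\chi_x\,\nu_N[\psi_x^n]\to-(F^j,\chi c_0\omega^n)_\cK .
\end{equation}
By the continuity of $\pi_p$ we have $\limsup_j\|F^j\|_\cK^2\le CA^2\pi_p[c_0(\omega^k)^2]+C|p|^2$.

\emph{Step 3: Positivity.} The bound $\|\partial\cF(w_j)\|^2\le C\sD$ gives, as $j\to\infty$,
\[
A^2\le CA^2\pi_p[c_0(\omega^k)^2]+C|p|^2 .
\]
Letting $A\to\infty$ and $k\to\infty$ shows $M(p)\ge c$. The upper bound is part of Lemma \ref{lem:corr}.

\emph{Step 4: Continuity.} Take $A=1$, $\Phi=1$ and $\chi=a^j$. Combine \eqref{eq:K1}, \eqref{eq:K2} and \eqref{eq:testm}, and let $j\to\infty$. With constants that are uniform in $k$ and locally uniform in $p$,
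\[
\big|\pi_p[c_0\omega^n\omega^k]-m\big|\le C_t\fl{\psi^n}+C\,\pi_p\big[(c_0\omega^n-m-\Theta)^2\big]^{1/2}+C_{m,\Theta}t^{-1/2}.
\]
As $k\to\infty$, the left side tends to $|M(p)-m|+O(1/n)$. Given $p_0$ and $\delta>0$, put $m=M(p_0)$ and choose $\Theta$ such that the middle term at $p=p_0$ is less than $\delta$ for all large $n$. Next choose $t$, and then $n$, so large that the other errors are less than $\delta$. The middle term is continuous in $p$. Hence $|M(p)-M(p_0)|\le4\delta$ near $p_0$.
\end{proof}

\section{Convergence of the dynamics}\label{sec:dyn}

Let $h(s)$ be the process with rates \eqref{eq:rates}, $|\lambda|\le1$, started from a deterministic configuration. Let $\nu_s$ be its law and $L^\lambda$ its generator. It is reversible with respect to $\mu^\lambda=e^{\lambda\one\cdot h}\mu$. Let $\cD_\lambda$ be the functional $\cD$ built from $\mu^\lambda$ and these rates. Then $\cD\le C(\cD_\lambda+\lambda^2N^2)$. The entropy dissipation inequality and \eqref{eq:CS} read
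\begin{gather}
\frac d{ds}\big(\cH(\nu_s)-\lambda\nu_s[\one\cdot h]\big)\le-4\cD_\lambda(\nu_s),\label{eq:diss}\\
\Big|\frac d{ds}\nu_s[\Gamma]\Big|^2\le C\,\cD_\lambda(\nu_s)\sum_x\|D_x\Gamma\|_\infty^2 .\label{eq:speed}
\end{gather}

\subsection{The hydrodynamic limit}

\begin{thm}\label{thm:hydro}
Let $0<\beta\le\beta_0$, $\alpha\in\R$ and $\lambda=\alpha/N$. Suppose that $H(h(0))\le CN^2$ and that $u^{h(0)}\to u_0$ in $L^1(\T)$, where $u_0$ is continuous. Then, for every $T>0$, equation \eqref{eq:pde} with mobility \eqref{eq:GK} has a unique solution $u$ with initial value $u_0$ in the sense of Definition \ref{def:sol}, and for every $\tau\in[0,T]$
\[
\big\|u^{h(N^2\tau)}-u(\tau)\big\|_{L^1(\T)}\to0\qquad\text{in probability.}
\]
\end{thm}

\begin{proof}
By Corollary \ref{cor:C11} and Theorem \ref{thm:mobility}, (A) holds. Uniqueness is thus Theorem \ref{thm:unique}.

\emph{Step 1: Compactness.} By \eqref{eq:speed}, $|\lambda\frac d{ds}\nu_s[\one\cdot h]|\le\cD_\lambda(\nu_s)+C\alpha^2$. Also $\nu_s|h_0|\le CN^3$ for $s\le N^2T$. Hence \eqref{eq:diss} and \eqref{eq:S} give
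\[
\sup_{\tau\le T}N^{-2}\nu_{N^2\tau}[H]+\int_0^T(\cD_\lambda+\cD)(\nu_{N^2\tau})\,d\tau\le C .
\]
By \eqref{eq:speed}, the maps $\tau\mapsto\nu_{N^2\tau}[\Phi(u^h)]$ are uniformly H\"older continuous for each cylinder function $\Phi$. The same holds for $\Phi(u)=(1+(u,1)^2)^{1/2}$, so $\nu_{N^2\tau}\|u^h\|_{L^1}$ is bounded. Along a subsequence, the law of $u^{h(N^2\tau)}$ thus converges to some $\Pi_\tau$ for every $\tau$. By convexity of $\cD$, the average of $\nu_{N^2\tau}$ over any interval $[\tau_1,\tau_2]$ is admissible. In particular, $\int_0^T\Pi_\tau[\|\partial\cF\|^2]\,d\tau<\infty$.

\emph{Step 2: The Liouville equation.} Let $\Phi$ be a cylinder function, with derivative $D\Phi=\sum_i\Phi_i\chi^i$, and let $g=g^n$. Put
\[
\Phi^N(h)=\Phi(u^h)+N^{-3}\sum_i\Phi_i(u^h)\sum_x\chi^i_xg_x=\Phi(u^h)+O(1/N).
\]
With $\varphi=N(L^\lambda-L)(h_0+g)$, Taylor's formula gives
\[
N^2L^\lambda\Phi^N=\sum_i\Phi_i(u^h)\sum_x\chi^i_x\Big(\frac{\psi^n_x}N+\frac{\varphi_x}{N^2}\Big)+O\Big(\frac1N+\sum_i\Big|N^{-2}\sum_x\chi^i_xb_x\Big|\Big).
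\]
The error vanishes in mean under any admissible sequence. Indeed, for $\Gamma=N^{-2}\chi\cdot h$ we have $\nu_N[(L\Gamma)^2]=-\cE(fL\Gamma,\Gamma)=O(1/N)$.

Since $\kappa$ is locally Lipschitz and $D_xH$ takes finitely many values, $\varphi$ converges uniformly to a local function along a subsequence. Detailed balance gives $\pi_p[L^\lambda_x\Gamma]=(1-e^{-\lambda})\pi_p[c_x^{\lambda,+}D_x\Gamma]$ for $\Gamma=h_0+g$. Summing over $x$, we find $\pi_p[\varphi]\to\alpha\pi_p[c_0\omega^n]$.

We now integrate over $[\tau_1,\tau_2]$. To the time-averaged laws, weighted with $\Phi_i$, we apply Theorem \ref{thm:mobility} and Proposition \ref{prop:LE}. Letting $N\to\infty$ and then $n\to\infty$ yields
\[
\Pi_{\tau_2}[\Phi]-\Pi_{\tau_1}[\Phi]=\int_{\tau_1}^{\tau_2}\Pi_\tau\Big[\big(D\Phi(u),\,M(\nabla u)(\alpha-\partial\cF(u))\big)\Big]d\tau .
\]

\emph{Step 3: Identification of the limit.} Embed $L^2$ in $\R^{\mathbb N}$ by the Fourier basis. We use the superposition principle \cite[Theorem 7.1]{AT14}: a weakly continuous family of probability measures on $\R^{\mathbb N}$ that solves the continuity equation, for a Borel vector field with integrable components, is the family of marginals of a law on the integral curves of that field. Here the $L^2$-norm of the field is square integrable, and $\Pi_0=\delta_{u_0}$. So almost every integral curve is a solution in the sense of Definition \ref{def:sol}. Hence a solution $u$ exists, and $\Pi_\tau=\delta_{u(\tau)}$ by uniqueness. The limit does not depend on the subsequence.
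\end{proof}

\subsection{Growth in a constant field}

\begin{thm}\label{thm:growth}
Let $0<\beta\le\beta_0$ and $h(0)=0$. There are $c,C>0$, depending only on $\beta$ and $\kappa$, such that for all $N\ge3$ and $\lambda\in(0,1]$
\[
c\lambda\le\liminf_{s\to\infty}\frac{\E h_0(s)}s\le\limsup_{s\to\infty}\frac{\E h_0(s)}s\le C\lambda .
\]
\end{thm}

\begin{proof}
By translation invariance, $\nu_s[\one\cdot h]=N^2\E h_0(s)$. For fixed $N$, \eqref{eq:diss} and \eqref{eq:S} give
\begin{equation}\label{eq:grow}
4\int_0^s\cD_\lambda(\nu_r)\,dr\le\lambda N^2\,\E h_0(s)+o(s).
\end{equation}
By \eqref{eq:speed}, $N^2(\E h_0(s))^2\le Cs\int_0^s\cD_\lambda(\nu_r)\,dr$. This proves the upper bound.

For the lower bound, regularize $\mu^\lambda$ instead of $\mu$. Up to a constant, $V_t(y)$ is replaced by $V_t(y+\lambda t\one)-\lambda\one\cdot y$. The proof of Proposition \ref{prop:transport}(i) is unchanged, with $B_t^0+\lambda t$ in place of $B_t^0$. For every $\nu$ it gives $I_t\le C\cD_\lambda(\nu)$, where now $f=\nu/\mu^\lambda$. By \eqref{eq:score},
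\[
I_t\ge N^{-2}\big(\E[\one\cdot\nabla\log f_t]\big)^2\ge N^{-2}\big(\lambda N^2-\|\one\cdot\nabla V_t\|_\infty\big)_+^2 .
\]
By Theorem \ref{thm:static}, $|\one\cdot\nabla V_t|=|\one\cdot\nabla(V_t-\bar V_t)|\le N^2t^{-100}$. Letting $t\to\infty$ shows that $\cD_\lambda(\nu)\ge c\lambda^2N^2$ for every $\nu$. Insert this in \eqref{eq:grow}.
\end{proof}

\appendix

\section{Correctors}

\begin{lem}\label{lem:corr}
The integral in \eqref{eq:GK} converges, and $0\le M(p)\le\pi_p[c_0]$. There are local functions $g^n$ such that $\fl{\psi^n}\to0$ and $\sup_{n,p}\pi_p[(\omega^n)^2]<\infty$. For every $p$, $\omega^n$ converges in $L^2(\pi_p)$ to a limit $\omega^\infty$, and
\[
\pi_p[c_0\omega^\infty]=\pi_p[c_0(\omega^\infty)^2]=M(p),\qquad|\pi_p[c_0\omega^n\omega^\infty]-M(p)|\le C/n .
\]
\end{lem}

\begin{proof}
Consider first $g^n=\int_0^nP_sb_0\,ds$, for which $\psi^n=P_nb_0$. The rates are bounded and of finite range. By the graphical construction, $g^n$ and $P_sb_0$, $s\le n$, are uniformly within $C_ne^{-R}$ of functions of the gradients at distance at most $R$ from the origin. For such functions, reversibility gives
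\[
\pi_p[b_xg]=-\pi_p[c_xD_xg],\qquad\pi_p[g'Lg]=-\sum_z\pi_p[c_zD_zg'D_zg].
\]
In particular, $k(s)=\sum_x\pi_p[b_xP_sb_0]$ converges absolutely. With $B_R=\sum_{x\in\Lambda_R}b_x$ we have $k(2s)=\lim_RR^{-2}\pi_p[(P_sB_R)^2]\ge0$. Expanding the product by the same identities, we get
\[
\pi_p[c_0\omega^n\omega^{n'}]=\pi_p[c_0]-\int_0^{n+n'}k(s)\,ds,\qquad n,n'\ge0 .
\]
The case $n=n'$ shows that $\int_0^\infty k\le\pi_p[c_0]$. Thus $\omega^n$ is a Cauchy sequence, and $\pi_p[c_0\omega^n\omega^\infty]=M(p)$ for all $n\ge0$.

By the first identity above, $\pi_p[B_Rg]^2\le CR^2\pi_p[-gLg]$. Taking $g=P_{2n}B_R$ and using the spectral theorem gives $\pi_p[(P_nB_R)^2]\le CR^2/n$, that is, $\fl{\psi^n}^2\le C/n$.

Finally, we replace $g^n$ by a local approximation. The difference $\tilde g$ changes $\omega^n$ by at most $\sum_z\|D_z\tilde g\|_\infty$, and
\[
\fl{L\tilde g}^2\le C\sum_z\|D_z\tilde g\|_\infty\sum_z\|D_zL\tilde g\|_\infty .
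\]
Both quantities can be made smaller than $1/n$.
\end{proof}

\section{Recovery sequences}

\begin{lem}\label{lem:rec}
For every continuous piecewise affine $w$ on $\T$ there are probability measures $\vartheta_N$ with $\vartheta_N[H]\le CN^2$, $\vartheta_N\|u^h-w\|^2\to0$ and $\limsup N^{-2}\cH(\vartheta_N)\le\cF(w)$.
\end{lem}

\begin{proof}
Let $W_x=Nw(x/N)$, fix $\delta$, $n$, $R$, and tile $\Lambda$ by squares of side $n$, up to a strip of width less than $n$. Consider a square on which $W$ is affine, with slope $p$. In it, independently of the other squares, sample $h'$ from $\pi_p$ conditioned to have oscillation at most $R$. Fix the additive constant so that $h'-W$ has average in $[0,1)$. Put
\[
h=\lfloor W+\zeta(h'-W)\rfloor,
\]
where the cutoff $\zeta$ vanishes on the boundary of the square, equals $1$ at distance at least $\delta n$ from it, and satisfies $|\nabla\zeta|\le C/(\delta n)$. On the remaining $O(nN)$ sites put $h=\lfloor W\rfloor$. Then $u^h\to w$ uniformly as $N\to\infty$.

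As $R\to\infty$, the effect of the conditioning on energy and entropy vanishes. By the ergodic theorem and the compactness of the embedding $BV\subset L^1$, the expectation of $\sum|h'-W|$ over the square is $o(n^3)$. The energy of the square is therefore at most $n^2(e(\pi_p)+C\delta+o(1))$ as $n\to\infty$. Its entropy is at least that of the gradients of $h'$ on $\{\zeta=1\}$, which is at least $n^2(s(\pi_p)-C\delta-o(1))$. By (S2), the claim follows from a diagonal argument, letting $N\to\infty$, $R\to\infty$, $n\to\infty$ and $\delta\to0$ in this order.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AT26} A. Aggarwal, F. Toninelli, \emph{Mixing times for Glauber dynamics of lozenge tilings of the hexagon}, arXiv:2605.26664.
\bibitem{AT14} L. Ambrosio, D. Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE 7 (2014).
\bibitem{AD} S. Armstrong, P. Dario, \emph{Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models}, Electron. J. Probab. 29 (2024).
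\bibitem{BB} R. Bauerschmidt, T. Bodineau, \emph{Log-Sobolev inequality for the continuum sine-Gordon model}, Comm. Pure Appl. Math. 74 (2021).
\bibitem{BD} R. Bauerschmidt, B. Dagallier, \emph{Log-Sobolev inequality for near critical Ising models}, Comm. Pure Appl. Math. 77 (2024).
\bibitem{BPR} R. Bauerschmidt, J. Park, P.-F. Rodriguez, \emph{The discrete Gaussian model, I and II}, Ann. Probab. 52 (2024).
\bibitem{Be} Ph. B\'enilan, \emph{\'Equations d'\'evolution dans un espace de Banach quelconque et applications}, Thesis, Orsay, 1972.
\bibitem{Br} H. Br\'ezis, \emph{Op\'erateurs maximaux monotones}, North-Holland, 1973.
\bibitem{BK} D. Brydges, T. Kennedy, \emph{Mayer expansions and the Hamilton--Jacobi equation}, J. Stat. Phys. 48 (1987).
\bibitem{CLMST} P. Caputo, E. Lubetzky, F. Martinelli, A. Sly, F. Toninelli, \emph{Dynamics of $(2+1)$-dimensional SOS surfaces above a wall}, Ann. Probab. 42 (2014).
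\bibitem{CE} Y. Chen, R. Eldan, \emph{Localization schemes: a framework for proving mixing bounds for Markov chains}, FOCS 2022.
\bibitem{CW} S. T. Chui, J. D. Weeks, \emph{Dynamics of the roughening transition}, Phys. Rev. Lett. 40 (1978).
\bibitem{Fo} H. F\"ollmer, \emph{A covariance estimate for Gibbs measures}, J. Funct. Anal. 46 (1982).
\bibitem{FrS} J. Fr\"ohlich, T. Spencer, \emph{The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas}, Comm. Math. Phys. 81 (1981).
\bibitem{Fu} T. Funaki, \emph{Interface motion from Glauber--Kawasaki dynamics of non-gradient type}, arXiv:2404.18364.
\bibitem{FuS} T. Funaki, H. Spohn, \emph{Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model}, Comm. Math. Phys. 185 (1997).
\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions}, Comm. Math. Phys. 118 (1988).
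\bibitem{KS} M. Katsoulakis, P. Souganidis, \emph{Stochastic Ising models and anisotropic front propagation}, J. Stat. Phys. 87 (1997).
\bibitem{LT} B. Laslier, F. Toninelli, \emph{Lozenge tiling dynamics and convergence to the hydrodynamic equation}, Comm. Math. Phys. 358 (2018).
\bibitem{OS} S. Ott, F. Schweiger, \emph{Quantitative delocalization for solid-on-solid models at high temperature and arbitrary tilt}, preprint, 2025.
\bibitem{Sc} R. H. Schonmann, \emph{Einstein relation for a class of interface models}, Comm. Math. Phys. 232 (2003).
\bibitem{Sh} S. Sheffield, \emph{Random surfaces}, Ast\'erisque 304 (2005).
\bibitem{Sp} H. Spohn, \emph{Interface motion in models with stochastic dynamics}, J. Stat. Phys. 71 (1993).
\bibitem{To} F. Toninelli, \emph{$(2+1)$-dimensional interface dynamics: mixing time, hydrodynamic limit and anisotropic KPZ growth}, Proc. ICM 2018, arXiv:1711.05571.
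\bibitem{Va} S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}, Pitman Res. Notes Math. 283 (1993).
\end{thebibliography}

\end{document}
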